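# Anomalous mean-field limit and long time dynamics for particles with critical divergence-free interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ Brownian particles on the two-dimensional torus, coupled in the mean-field scaling by a divergence-free kernel with an even singularity of degree $-2$. The main example is the Darcy kernel of the incompressible porous media equation. These kernels lie just outside $H^{-1}$ and $L^1$. We prove propagation of chaos without cutoff, at every positive temperature and uniformly in time, with relative entropy $O(\log N/N)$ per particle. The limit is not the McKean–Vlasov equation. It contains an additional half-Laplacian acting on the square of the density, with a coefficient independent of the temperature. The McKean–Vlasov equation is recovered when the kernel is smoothed at a subexponentially small scale.

## 1. Introduction

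This paper determines the large $N$ behavior of the particle system

$$
dX_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\,dt+\sqrt{2\sigma}\,dB_i,\qquad 1\le i\le N, \tag{1.1}
$$

for a class of divergence-free kernels for which the usual mean-field prediction is wrong. The positions belong to $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, the temperature $\sigma$ is positive, and the $B_i$ are independent Brownian motions, independent of the initial positions. Away from collisions, the joint density $f_N$ solves the Liouville equation

$$
Pf_N=0,\qquad P=\partial_t+\frac1N\sum_{i\ne j}K(x_i-x_j)\cdot\nabla_{x_i}-\sigma\sum_i\Delta_{x_i}. \tag{1.2}
$$

Let $f_{k,N}$ be the law of the first $k$ particles. For independent initial positions, one expects $f_{k,N}\to\bar f^{\otimes k}$, where $\bar f$ solves the McKean–Vlasov equation

$$
\partial_t\bar f+(K\star\bar f)\cdot\nabla\bar f=\sigma\Delta\bar f. \tag{1.3}
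$$

This is classical for Lipschitz kernels [20]. It was proved for the Biot–Savart kernel by Osada [17] and by Fournier, Hauray and Mischler [10]. Jabin and Wang [12] obtained relative entropy estimates for $W^{-1,\infty}$ kernels, which were made uniform in time in [11]. Modulated energy methods cover Coulomb and Riesz flows and certain attractive interactions [18, 6], and general deterministic flows are studied in [16]. Other approaches use the hierarchy of marginals [14] or the dual Liouville equation [5, 9]. Uniform in time rates for $L^p$ kernels are given in [7].

Our starting point is the work of Béjar-López, Blaustein, Jabin and Soler [3]. They bound the marginals uniformly in $t$ and $N$ for divergence-free kernels in $H^{-1}$ at high temperature, and note that a mean-field limit follows. In all these works the limit is the formal mean-field equation. This leaves two questions. Is $H^{-1}$ a real threshold, and if so, is there still a reduced model beyond it?

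We answer both questions in dimension two. For example, let $u=K\star\rho$ be given by Darcy's law

$$
u=-\nabla p-(\rho-1)e_2,\qquad \operatorname{div}u=0.
$$

This kernel misses $H^{-1}$ by a logarithmic divergence. We prove that the particles are asymptotically independent, uniformly in time, and that their density solves

$$
\partial_t\rho+u\cdot\nabla\rho+\frac1{2\sqrt2}(-\Delta)^{1/2}(\rho^2)+\frac12\partial_2(\rho^2)=\sigma\Delta\rho. \tag{1.4}
$$

To our knowledge, neither this limit nor the failure of (1.3) for such kernels was known.

The following heuristic, which is not used in the proofs, explains the new term. Since the singularity is even, two particles at distance $r\ll1$ travel together at speed of order $1/(Nr^2)$, while their separation performs a Brownian motion. Each visit to a dyadic scale lasts a time of order $r^2$ and moves the pair by about $1/N$ in a random direction. The separation reaches $e^{-\zeta N}$ with probability of order $1/(\zeta N)$. Such an excursion makes about $(\zeta N)^2$ visits, so it moves the pair by about $\zeta$. A particle has $N$ possible partners, and therefore makes jumps larger than $\zeta$ at a rate of order $1/\zeta$. This is the rate of a Cauchy process.

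The mechanism is related to Spitzer's Cauchy law for planar Brownian motion [19]. Macroscopic effects of exponentially small scales are familiar from the two-dimensional Bose gas [15, 13] and from homogenization in perforated domains [8]. From these theories we borrow the idea of correcting a trial state by a zero-energy solution. We test this state against bounded solutions of the backward equation, following the duality principle of [5]. Writing the interaction in divergence form goes back to [17, 12].

Section 2 states the results. Section 3 proves a quadratic form bound for the fluctuating field, and Section 4 constructs an approximate solution of (1.2). They are combined in Section 5 to prove the two main theorems. Section 6 compares the two limit equations. The appendices treat the well-posedness of the limit equations and of the particle system.

## 2. Main results

We write $|y|$ for the distance to the origin in $\mathbb T^2$, $(r,\theta)$ for polar coordinates, and $y^\perp=(-y_2,y_1)$. We assume that $K=\nabla^\perp\psi$, with $\psi\in C^\infty(\mathbb T^2\setminus\{0\})$, and that

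$$
\psi-\psi_0\ \text{ is smooth near }0,\qquad \psi_0(y)=\frac{m(\theta)}r,\qquad m(\theta+\pi)=-m(\theta), \tag{2.1}
$$

for some smooth $m\not\equiv0$. Thus $K\in W^{-1,p}$ for every $p<2$, but $K\notin H^{-1}$. In (1.1) the kernel is evaluated pointwise. In the limit equations, $K\star\rho$ means $\psi\star\nabla^\perp\rho$.

Set $n(\theta)=m(\theta)(\cos\theta,\sin\theta)$, which is $\pi$-periodic. The singular part of $K$ is the even field

$$
K_0=\nabla^\perp\psi_0=-\frac{n'(\theta)}{r^2}.
$$

Denoting the angular average by $\langle\cdot\rangle$, define

$$
Q(\xi)=\langle(\xi\cdot n)^2\rangle-\langle\xi\cdot n\rangle^2,\qquad b=2\pi\langle n\rangle^\perp.
$$

The form $Q$ is positive definite. Indeed, for $\xi\neq0$ the function $\xi\cdot n$ vanishes somewhere but not identically, so it is not constant.

Let $\mathcal Q$ be the Fourier multiplier with symbol $\sqrt{Q(\xi)}$, $\xi\in2\pi\mathbb Z^2$. The reduced model is

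$$
\partial_t\rho+(K\star\rho)\cdot\nabla\rho+\mathcal A(\rho^2)=\sigma\Delta\rho,\qquad \mathcal A=2\pi\mathcal Q-b\cdot\nabla. \tag{2.2}
$$

For Darcy's law, $\psi=\partial_1G$, where $G$ is the mean-zero Green function of $-\Delta$. Then $m=-\cos\theta/(2\pi)$, $Q(\xi)=|\xi|^2/(32\pi^2)$ and $b=-e_2/2$, which gives (1.4).

Throughout, $\rho^0$ is a smooth, strictly positive probability density. We denote by $\rho$ and $\bar f$ the global smooth solutions of (2.2) and (1.3) with this initial datum, constructed in Appendix A. The relative entropy per particle is

$$
\mathcal H_N(f\,|\,g)=\frac1N\int_{\mathbb T^{2N}}f\log\frac fg.
$$

**Theorem 2.1.** *Assume (2.1) and let $\sigma>0$. For every $N\ge2$ and every initial probability density $f_N^0$, system (1.1) almost surely has a unique global solution without collisions. Its law satisfies*

$$
\sup_{t\ge0}\mathcal H_N\big(f_N(t)\,|\,\rho(t)^{\otimes N}\big)\le C\left(\mathcal H_N\big(f_N^0\,|\,(\rho^0)^{\otimes N}\big)+\frac{\log N}N\right),
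$$

*where $C$ depends only on $\psi$, $\sigma$ and $\rho^0$.*

No smallness is required of the kernel or of $\rho^0-1$, and the initial positions may be correlated. Subadditivity of entropy and Pinsker's inequality give the following consequence.

**Corollary 2.2** (Uniform propagation of chaos). *If $f_N^0=(\rho^0)^{\otimes N}$, then for $1\le k\le N$,*

$$
\sup_{t\ge0}\|f_{k,N}(t)-\rho(t)^{\otimes k}\|_{L^1}\le C\sqrt{\frac{k\log N}N}.
$$

We next consider regularized interactions. Fix a smooth $\vartheta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put

$$
\vartheta_\varepsilon(y)=\vartheta(|y|/\varepsilon),\qquad \psi_\varepsilon=(1-\vartheta_\varepsilon)\psi,\qquad K_\varepsilon=\nabla^\perp\psi_\varepsilon.
$$

Let $f_N^\varepsilon$ be the law of (1.1) with the smooth divergence-free kernel $K_\varepsilon$.

**Theorem 2.3.** *Under the same assumptions, for $0<\varepsilon\le1/N$,*

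$$
\sup_{t\ge0}\mathcal H_N\big(f_N^\varepsilon(t)\,|\,\bar f(t)^{\otimes N}\big)\le C\left(\mathcal H_N\big(f_N^0\,|\,(\rho^0)^{\otimes N}\big)+\frac{\log(1/\varepsilon)}N\right),
$$

*with $C$ independent of $N$, $\varepsilon$ and $f_N^0$.*

Cutoffs as small as $e^{-o(N)}$ therefore lead to (1.3). The last result shows that the two limits differ, so that removing the cutoff does not commute with $N\to\infty$.

**Proposition 2.4.**

1. *If $\rho^0\not\equiv1$ and $f_N^0=(\rho^0)^{\otimes N}$, then for all sufficiently small $t>0$,*
$$
\lim_{N\to\infty}\|f_{1,N}(t)-\bar f(t)\|_{L^1}>0.
$$
2. *There is $j_0>0$, depending only on $m$, such that*
$$
\|\rho(t)-1\|_{L^2}\le e^{-(4\pi^2\sigma+j_0)t}\|\rho^0-1\|_{L^2}.
$$
*In contrast, $\bar f(t)-1=e^{-4\pi^2\sigma t}(\rho^0-1)$ when $\rho^0=1+\frac12\cos(\xi\cdot x)$ with $\xi=(2\pi,0)$.*

Thus, in dimension two, the McKean–Vlasov limit for divergence-free kernels does not extend from $H^{-1}$ to any $W^{-1,p}$ with $p<2$, however high the temperature. Reinterpreting $K\star\rho$ by adding a Dirac mass to $K$ does not repair it, since this only changes $b$. Moreover, the true limit relaxes at a rate that stays positive as $\sigma\to0$.

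We do not treat dimensions $d\ge3$, nor the crossover at cutoffs $e^{-cN}$.

## 3. A form bound for the fluctuating field

The errors in our approximate solution will be divergences of fields generated by a kernel of size

$$
\omega_a(y)=\frac1{|y|+a}.
$$

We show that diffusion controls such fields at a cost proportional to $\log(1/a)$, up to a remainder that is a power of $a$. It is essential in Section 5 that the cost is linear in $\log(1/a)$.

**Lemma 3.1.** *Let $M\ge1$ and $c_0>0$. There are $\delta\in(0,1]$ and $C$, depending only on $M$ and $c_0$, with the following property. Let $\mu$ be a probability density with $M^{-1}\le\mu\le M$. Let $N\ge2$, $\log N\le D\le\delta N$ and $a=e^{-4D}$. Suppose that $Z:\mathbb T^2\times\mathbb T^2\to\mathbb R^2$ satisfies*

$$
|Z(x,x')|\le\omega_a(x-x'),\qquad \int Z(x,x')\mu(x')\,dx'=0,
$$

*and set*

$$
W_i=\frac1N\sum_{j\ne i}Z(x_i,x_j). \tag{3.1}
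$$

*Then every smooth $v$ on $\mathbb T^{2N}$ with $|v|\le1$ satisfies*

$$
\int v^2\sum_i|W_i|^2\,\mu^{\otimes N}\le c_0\int|\nabla v|^2\mu^{\otimes N}+CD\int v^2\mu^{\otimes N}+Ce^{-2D}.
$$

*Proof.* We estimate the term $i=N$. Regard $x_1,\dots,x_{N-1}$ as independent with law $\mu$, and put

$$
\nu=\frac1N\sum_{j<N}\delta_{x_j},\qquad W(x)=\int Z(x,x')\,\nu(dx').
$$

We use the elementary bound $\omega_a\star\omega_a\le C\log(1+\omega_a)$.

*Step 1: the $L^2$ norm.* We claim that

$$
\|W\|_{L^2}^2\le CD/N \tag{3.2}
$$

outside an event of probability at most $Ce^{-11D}$. Write

$$
N\|W\|_{L^2}^2=\frac1N\sum_{j,l<N}\Gamma(x_j,x_l),\qquad \Gamma(x,x')=\int Z(z,x)\cdot Z(z,x')\,dz.
$$

The kernel $\Gamma$ is centered in each variable, and $|\Gamma(x,x')|\le C\log(1+\omega_a(x-x'))$. The diagonal contributes at most $CD$.

The off-diagonal part is four times the average, over all $I\subset\{1,\dots,N-1\}$, of

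$$
U_I=\sum_{j\in I}\phi(x_j),\qquad \phi(x)=\frac1N\sum_{l\notin I}\Gamma(x,x_l).
$$

Condition on $(x_l)_{l\notin I}$. We have $\int\phi\,\mu=0$. Since $1/|y|$ is integrable, Jensen's inequality gives $\int e^{2c'|\phi|}\mu\le C$ for a fixed $c'>0$. Using $e^s\le1+s+s^2e^{|s|}$ and Cauchy–Schwarz, we obtain, for $0<c\le c'$,

$$
\int e^{c\phi}\mu\le1+Cc^2\|\phi\|_{L^4}^2,\qquad\text{hence}\qquad \mathbb Ee^{cU_I}\le\mathbb E\exp\big(Cc^2N\|\phi\|_{L^4}^2\big).
$$

The norms $\|\Gamma(\cdot,x')\|_{L^4}$ are bounded. Expanding the fourth moment therefore gives $\mathbb E\|\phi\|_{L^4}\le CN^{-1/2}$, and changing one $x_l$ changes $\|\phi\|_{L^4}$ by at most $C/N$. The bounded differences inequality [4] yields

$$
\mathbb P\big(\sqrt N\|\phi\|_{L^4}>C+s\big)\le e^{-s^2/C}.
$$

Thus $\mathbb Ee^{cU_I}\le C$ for a small fixed $c$, uniformly in $I$. Jensen's inequality in $I$ and Markov's inequality prove the claim.

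*Step 2: logarithmic potentials.* For $0<\eta\le1$, let

$$
\Pi_\eta=\log(1+\eta\omega_a)\star\nu.
$$

By independence, $\mathbb Ee^{N\Pi_\eta(x)}\le(1+C\eta)^N$. Hence $\Pi_\eta(x)\le C\eta+19D/N$ with probability at least $1-e^{-19D}$.

If $|x-x_*|\le a$, then $\Pi_\eta(x)\le2\Pi_\eta(x_*)$. A union bound over a net of $Ce^{8D}$ points shows that, for each fixed $\eta$,

$$
\|\Pi_\eta\|_\infty\le C(\eta+D/N),\qquad \|\Pi_1\|_\infty\le C, \tag{3.3}
$$

outside an event of probability at most $Ce^{-11D}$. These constants do not depend on $\eta$.

*Step 3: a small Kato norm.* Assume (3.2) and (3.3). For $x\in\mathbb T^2$ and $s>0$, we have

$$
\int_{|z-x|<s}|W(z)|^2dz\le C\int\frac{s}{s+|x-x'|+a}\,\nu(dx'). \tag{3.4}
$$

To see this, use $|W|\le\omega_a\star\nu$ and split $\nu=\nu_1+\nu_2$, where $\nu_1$ is the restriction to $\{|x-x'|+a\le2s\}$. For the first part,

$$
\|\omega_a\star\nu_1\|_{L^2}^2\le C\|\Pi_1\|_\infty\,\nu_1(\mathbb T^2).
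$$

On the support of $\nu_2$ we have $\omega_a(z-x')\le3/(s+|x-x'|+a)$ whenever $|z-x|<s$. Cauchy–Schwarz in $\nu_2$ completes the proof of (3.4).

Integrating (3.4) against $ds/s$ on $(0,\eta)$ gives

$$
\int\log_+\frac\eta{|x-z|}\,|W(z)|^2dz\le C\,\Pi_\eta(x).
$$

Since $|G(y)|\le C\log(e/|y|)$, it follows that

$$
\kappa:=\big\||G|\star|W|^2\big\|_\infty\le C\left(\eta+\frac DN\log\frac e\eta\right).
$$

We can make $\kappa$ as small as we wish by choosing first $\eta$ and then $\delta$.

*Step 4: conclusion.* We use the standard form bound for Kato potentials (compare [1]). The Schur test with weight $|W|$ shows that the operator with kernel $|W(x)|G(x-z)|W(z)|$ has norm at most $\kappa$. Thus $|W|(-\Delta)^{-1/2}$ has norm at most $\sqrt\kappa$ on mean-zero functions. Splitting $v$ into its average in $x_N$ and the remainder, we get

$$
\int|W|^2v^2\,dx_N\le2\kappa\int|\nabla_{x_N}v|^2dx_N+2\|W\|_{L^2}^2\int v^2\,dx_N.
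$$

Inserting the weight $\mu(x_N)$ costs a factor $M^2$, and we arrange that $2M^2\kappa\le c_0$. The exceptional events contribute at most $Ca^{-2}e^{-11D}=Ce^{-3D}$. We integrate in the other variables, sum over $i$, and use $N\le e^D$. ∎

## 4. An approximate solution of the Liouville equation

We now modify a product density wherever two particles are within distance $a$. Inside this disc we solve the singular two-body equation exactly. The flux of that solution through the boundary produces the term $\mathcal A(\rho^2)$.

In this section $N$ is large, $D\ge\log N$, and

$$
a=e^{-4D},\qquad \Lambda=e^{2D},\qquad \lambda(t)=e^{-\sigma t}+\frac1N.
$$

Constants are independent of $t$, $N$ and $D$.

It is convenient to work with finitely many frequencies. Truncate the Fourier series of $\rho^2$ to $|\xi|\le\sqrt N$, take the square root, and normalize its mass to one. Call the resulting density $\mu(t)$. Then $\mu^2$ is a trigonometric polynomial. By Lemma A.1, both $\mu-\rho$ and $\partial_t(\mu-\rho)$ are $O(N^{-2})$ in $C^6$. In particular,

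$$
\begin{gathered}
\|\mu-1\|_{C^6}\le C\lambda,\qquad c\,\rho^{\otimes N}\le\mu^{\otimes N}\le C\rho^{\otimes N},\\
\partial_t\mu+(K\star\mu)\cdot\nabla\mu+\mathcal A(\mu^2)-\sigma\Delta\mu=O(N^{-2}).
\end{gathered}\tag{4.1}
$$

### 4.1. The two-body problem

For a close pair, let $y=x_i-x_j$ and let $z$ be the midpoint. Since $K_0$ is even,

$$
K(y)\cdot\nabla_{x_i}+K(-y)\cdot\nabla_{x_j}=K_0(y)\cdot\nabla_z+\text{a vector field with bounded coefficients}. \tag{4.2}
$$

Also $\Delta_{x_i}+\Delta_{x_j}=2\Delta_y+\frac12\Delta_z$. The singular part of $P$ is therefore

$$
P_0=-2\sigma\Delta_y+\frac1NK_0(y)\cdot\nabla_z.
$$

**Lemma 4.1.** *There is a real function $h(t,z,y)$, smooth for $y\neq0$ and even in $y$, such that $P_0h=0$. For $0<r\le a$ and $i+j\le2$,*

$$
\begin{gathered}
c\le h\le C,\qquad |\partial_th|\le C,\qquad |\nabla_z^i\nabla_y^jh|\le Cr^{-j},\\
|\nabla_yh|\le Cr^{-1}(r/a)^{c/N}.
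\end{gathered}\tag{4.3}
$$

*For $a/2\le r\le a$ and $i\le1$,*

$$
\begin{gathered}
|\nabla_z^i(h-\mu^2)|+a|\nabla_z^i\nabla_yh|\le C\lambda/N,\\
r\partial_rh=\frac{\mathcal Q(\mu^2)}{2\sigma N}+O(\lambda N^{-2}).
\end{gathered}\tag{4.4}
$$

*Here $\mu^2$ is evaluated at $(t,z)$.*

*Proof.* For small $\tau\in\mathbb R^2$, consider the problem

$$
-\varphi_\tau''-\mathrm i(\tau\cdot n')\varphi_\tau=E(\tau)\varphi_\tau,\qquad \langle\varphi_\tau\rangle=1,
$$

on $\pi$-periodic functions. Its linearization at $\tau=0$, $(\varphi,E)=(1,0)$ is the map $(\dot\varphi,\dot E)\mapsto-\dot\varphi''-\dot E$. This is an isomorphism from $\{\dot\varphi\in C^2:\langle\dot\varphi\rangle=0\}\times\mathbb C$ onto $C^0$.

The implicit function theorem gives a locally unique solution, smooth in $\tau$, with $\varphi_\tau=1+O(|\tau|)$ in $C^2$. The equation makes it smooth in $\theta$. By uniqueness, replacing $\tau$ by $-\tau$ conjugates $\varphi_\tau$ and $E(\tau)$.

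Averaging the equation gives $E(\tau)=\mathrm i\langle(\tau\cdot n)\varphi_\tau'\rangle=O(|\tau|^2)$. Integrating the equation once then gives

$$
\varphi_\tau'=-\mathrm i\,\tau\cdot(n-\langle n\rangle)+O(|\tau|^2),\qquad\text{so}\qquad E(\tau)=Q(\tau)+O(|\tau|^3).
$$

Since $Q$ is positive definite, the principal square root $\alpha(\tau)$ of $E(\tau)$ satisfies

$$
\alpha(\tau)=\sqrt{Q(\tau)}+O(|\tau|^2),\qquad \operatorname{Re}\alpha(\tau)\ge c|\tau|. \tag{4.5}
$$

Define

$$
h=\sum_{|\xi|\le\sqrt N}\widehat{\mu^2}(t,\xi)\,e^{\mathrm i\xi\cdot z}\left(\frac ra\right)^{\alpha(\tau)}\varphi_\tau(\theta),\qquad \tau=\frac\xi{2\sigma N}.
$$

Applying $P_0$ multiplies each term by $2\sigma r^{-2}(E-\alpha^2)=0$.

The upper bounds in (4.3) follow by termwise differentiation. For the last one, note that the term $\xi=0$ is independent of $y$, and that $\operatorname{Re}\alpha\ge c/N$ for all other terms.

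For $a/2\le r\le a$, the factor $(r/a)^\alpha\varphi_\tau$ equals $1+O(|\tau|)$ and its gradient is $O(|\tau|/a)$. Together with (4.5) and $\sum_\xi|\xi|^2|\widehat{\mu^2}(\xi)|\le C\lambda$, this proves (4.4).

Finally, (4.5) implies $|e^{-s\alpha(\tau)}-e^{-s\sqrt{Q(\tau)}}|\le C|\tau|$ uniformly in $s\ge0$. Hence

$$
h=e^{-\zeta\mathcal Q}(\mu^2)+O(1/N),\qquad \zeta=\frac{\log(a/r)}{2\sigma N}.
$$

The operator $e^{-\zeta\mathcal Q}$ is convolution with a probability measure, namely a periodized linear image of the Poisson kernel. This gives $h\ge c$. ∎

### 4.2. The $N$-body construction

For an unordered pair $q=\{i,j\}$, write $r_q=|x_i-x_j|$. To stay away from collisions we use

$$
\chi=\prod_q\vartheta\left(\frac{\log(1/r_q)}\Lambda\right). \tag{4.6}
$$

This smooth function is supported in $\Omega=\{r_q\ge e^{-\Lambda}\text{ for all }q\}$.

**Proposition 4.2.** *There is a smooth function $g_N$, supported in $\Omega$, such that*

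$$
c\chi^2\mu^{\otimes N}\le g_N\le C\mu^{\otimes N},\qquad \int(1-\chi^2+|\nabla\chi|^2)\mu^{\otimes N}\le CN^Ce^{-2D}, \tag{4.7}
$$

*and*

$$
Pg_N=\chi^2\Big(\sum_i\operatorname{div}_{x_i}(W_i\mu^{\otimes N})+V\mu^{\otimes N}\Big)+R. \tag{4.8}
$$

*Here $|V|\le C\lambda$ and $\|R\|_{L^1}\le CN^Ce^{-2D}$. The fields $W_i$ have the form (3.1), with a smooth kernel satisfying*

$$
|Z(x,x')|\le C\lambda\,\omega_a(x-x'),\qquad \int Z(x,x')\mu(x')\,dx'=0.
$$

*Proof. Step 1: the effective interaction.* Set

$$
w=\vartheta_a\left(\frac h{\mu^2}-1\right),\qquad h^*=\mu^2(1+w)=\mu^2+\vartheta_a(h-\mu^2).
$$

Using $P_0h=0$, we find

$$
NP_0h^*=\nabla^\perp\big((1-\vartheta_a)\psi_0\big)\cdot\nabla\mu^2+S, \tag{4.9}
$$

where

$$
S=\psi_0\nabla^\perp\vartheta_a\cdot\nabla\mu^2-2\sigma N\big(2\nabla\vartheta_a\cdot\nabla_yh+(h-\mu^2)\Delta\vartheta_a\big).
$$

The function $S$ is even in $y$ and supported in $a/2\le r\le a$. By (4.4), $|S|+|\nabla_zS|\le C\lambda a^{-2}$.

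Polar coordinates give $\int\psi_0\nabla^\perp\vartheta_a\,dy=-b$. Integrating the last term of $S$ by parts and using (4.4), we obtain

$$
\begin{aligned}
\int S\,dy&=-b\cdot\nabla\mu^2-2\sigma N\int_0^{2\pi}\!\!\int_{a/2}^a(\partial_r\vartheta_a)\,r\partial_rh\,dr\,d\theta\\
&=\mathcal A(\mu^2)+O(\lambda/N).
\end{aligned}
$$

From now on we view $S$ as a symmetric function of the two positions. Since $a\le1/N$,

$$
S_1(x):=\int S(x,x')\,dx'=\mathcal A(\mu^2)(x)+O(\lambda/N),\qquad S_0:=\int S_1=O(\lambda/N). \tag{4.10}
$$

*Step 2: assembling the pairs.* By (4.3), $w$ takes its values in a fixed compact subinterval of $(-1,\infty)$. Choose a smooth $\beta:\mathbb R\to[c,C]$, with bounded derivatives, such that $\beta(s)=1+s$ near that interval. Define

$$
g=\beta\Big(\sum_qw_q\Big)\mu^{\otimes N},\qquad g_N=\chi^2g,
$$

where $w_q$ is $w$ evaluated on the pair $q$. The first part of (4.7) is immediate.

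Introduce

$$
F=\sum_i\frac{\partial_t\mu-\sigma\Delta\mu}\mu(x_i)+\frac1N\sum_{i\ne j}\left[K_a(x_i-x_j)\cdot\nabla\log\mu(x_i)+\frac{S(x_i,x_j)}{2\mu(x_i)\mu(x_j)}\right]
$$

and

$$
\mathcal E=\sum_q\frac{\mathbf 1_{r_q\le a}}{r_q}\Big(1+\sum_{q'\ne q}r_{q'}^{-2}\Big).
$$

Under $\mu^{\otimes N}$, the relative positions of two distinct pairs have a bounded joint density, even if the pairs share a particle. Therefore

$$
\int_\Omega\mathcal E\,\mu^{\otimes N}\le CN^4a\Lambda=CN^4e^{-2D}. \tag{4.11}
$$

We claim that

$$
|Pg-F\mu^{\otimes N}|\le CN^C\mathcal E\,\mu^{\otimes N}\qquad\text{on }\Omega. \tag{4.12}
$$

Call a pair close if $r_q\le a$. There are three cases.

*No pair is close.* Locally $g=\mu^{\otimes N}$, $K_a=K$ and $S=0$, so the left side of (4.12) vanishes.

*Only $q=\{i,j\}$ is close.* Locally,

$$
g=h^*(z,y)\,\frac{\mu(x_i)\mu(x_j)}{\mu(z)^2}\prod_{l\notin q}\mu(x_l).
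$$

The middle factor is smooth and equals one at $y=0$. By (4.2) and (4.3), $Pg$ equals $(P_0h^*)\prod_{l\notin q}\mu(x_l)$, up to polynomially many terms bounded by $Cr_q^{-1}\mu^{\otimes N}$ or by $Cr_q^{-1}r_{q'}^{-2}\mu^{\otimes N}$ with $q'\ne q$.

The terms of $F\mu^{\otimes N}$ that do not come from the pair $q$ obey the same bounds. For that pair,

$$
\begin{aligned}
&K_a(y)\cdot\nabla\mu(x_i)\,\mu(x_j)+K_a(-y)\cdot\nabla\mu(x_j)\,\mu(x_i)\\
&\qquad=\nabla^\perp\big((1-\vartheta_a)\psi_0\big)(y)\cdot\nabla\mu^2(z)+O(1/a).
\end{aligned}
$$

Since $1/a\le1/r_q$, (4.12) follows from (4.9).

*At least two pairs are close.* Let $r_*=\min_qr_q$. By (4.2), the singular drift of a pair does not differentiate its own $w_q$ in $y$. By (4.3), each term of $Pg$ and of $F\mu^{\otimes N}$ is thus bounded by $C\mu^{\otimes N}$ times either $r_*^{-2}$ or $\mathbf 1_{r_q\le a}r_q^{-1}r_{q'}^{-2}$ with $q'\ne q$. Both quantities are at most $\mathcal E$, the first because there is a second close pair. This proves (4.12).

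*Step 3: the factor $\chi$.* We have

$$
Pg_N-\chi^2Pg=gP(\chi^2)-2\sigma\nabla g\cdot\nabla(\chi^2). \tag{4.13}
$$

Each factor in (4.6) varies only where $e^{-\Lambda}\le r_q\le e^{-\Lambda/2}$, and $e^{-\Lambda/2}\le a/2$. Its gradient is $O(\Lambda^{-1}r_q^{-1})$. Its Laplacian is $O(\Lambda^{-2}r_q^{-2})$, because $\log r$ is harmonic. It is annihilated by the singular drift $K_0\cdot\nabla_z$ of its own pair.

Using the last bound in (4.3), both (4.13) and $|\nabla\chi|^2\mu^{\otimes N}$ are therefore bounded in absolute value by

$$
CN^C\,\mathbf 1_\Omega\left[\mathcal E+\sum_q\frac{\mathbf 1_{r_q\le a}}{r_q^2}\left(\frac1{\Lambda^2}+\frac{(r_q/a)^{c/N}}\Lambda\right)\right]\mu^{\otimes N}.
$$

Each term of the last sum has integral at most $CN/\Lambda$. Also $\int(1-\chi^2)\mu^{\otimes N}\le CN^2a^2$. With (4.11) and (4.12), this proves (4.7) and shows that

$$
R:=Pg_N-\chi^2F\mu^{\otimes N}
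$$

satisfies $\|R\|_{L^1}\le CN^Ce^{-2D}$.

*Step 4: divergence form.* The function $S(\cdot,x')-S_1(x')\mu$ has mean zero. We may therefore define

$$
Z_0(x,x')=-\psi_a(x-x')\nabla^\perp\log\mu(x)+\frac{\nabla\Delta^{-1}\big[S(\cdot,x')-S_1(x')\mu\big](x)}{2\mu(x)\mu(x')}
$$

and

$$
Z(x,x')=Z_0(x,x')-\int Z_0(x,x'')\mu(x'')\,dx''.
$$

The bounds $|\nabla G(y)|\le C/|y|$ and $|S|\le C\lambda a^{-2}\mathbf 1_{|x-x'|\le a}$ give $|Z|\le C\lambda\,\omega_a(x-x')$. A direct computation yields

$$
\begin{aligned}
\frac{\operatorname{div}_x(\mu Z)}{\mu(x)}={}&\big(K_a(x-x')-K_a\star\mu(x)\big)\cdot\nabla\log\mu(x)\\
&+\frac12\left(\frac{S(x,x')}{\mu(x)\mu(x')}-\frac{S_1(x)}{\mu(x)}-\frac{S_1(x')}{\mu(x')}+S_0\right).
\end{aligned}
$$

Summing over $i\ne j$, we obtain (4.8) with

$$
V=\sum_i\frac1{\mu(x_i)}\left[\partial_t\mu-\sigma\Delta\mu+\frac{N-1}N\big((K_a\star\mu)\cdot\nabla\mu+S_1\big)\right](x_i)-\frac{N-1}2S_0.
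$$

Finally, $\|(K_a-K)\star\mu\|_\infty\le\|\vartheta_a\psi\|_{L^1}\|\nabla\mu\|_\infty\le Ca$. By (4.1) and (4.10), the bracket is $O(\lambda/N)$. This is where equation (2.2) is used. Hence $|V|\le C\lambda$. ∎

## 5. Uniform in time propagation of chaos

We test $g_N$ against the square of a bounded solution of the backward equation. Boundedness controls the remainder $R$, and Lemma 3.1 controls the divergence term. This shows that events which are very unlikely under $\rho(t)^{\otimes N}$ are unlikely for the particles. We then convert that statement into an entropy bound.

### 5.1. Proof of Theorem 2.1

Absence of collisions is proved in Appendix B. We first establish the estimate for $f_N^\varepsilon$, with $\varepsilon\le\exp(-e^{2N})$. For every $D\le N$, the kernels $K_\varepsilon$ and $K$ then define the same operator on $\Omega$. Write

$$
H(t)=N\mathcal H_N\big(f_N^\varepsilon(t)\,|\,\rho(t)^{\otimes N}\big),
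$$

and assume that $H(0)<\infty$.

*Step 1: reduction to $t\le N$.* The regularized drift is divergence-free, so the entropy of $f_N^\varepsilon$ decreases at the rate $\sigma\int|\nabla f_N^\varepsilon|^2/f_N^\varepsilon$. On the unit torus of any dimension, probability densities satisfy the logarithmic Sobolev inequality $8\pi^2\int f\log f\le\int|\nabla f|^2/f$ (see [2]). Together with Lemma A.1, this gives

$$
H(t)\le H(0)+CNe^{-\sigma t}. \tag{5.1}
$$

The theorem follows when $t\ge N$ or $N$ is bounded. We now take $N$ large and fix $0<T\le N$.

*Step 2: the backward energy estimate.* Let $L$ be the generator of the regularized system. Let $\Phi$ solve $\partial_t\Phi+L\Phi=0$ on $[0,T]$, with smooth terminal datum taking values in $[0,1]$. Then $0\le\Phi\le1$, and

$$
\frac d{dt}\int\Phi^2g_N=2\sigma\int|\nabla\Phi|^2g_N+\int\Phi^2Pg_N.
$$

Set $v=\chi\Phi$. Proposition 4.2 and an integration by parts give, for a fixed $c_1>0$,

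$$
\begin{aligned}
\frac d{dt}\int\Phi^2g_N\ge{}&c_1\int|\nabla v|^2\mu^{\otimes N}-2\int v\sum_iW_i\cdot\nabla_{x_i}v\;\mu^{\otimes N}\\
&-C\lambda\int v^2\mu^{\otimes N}-CN^Ce^{-2D}.
\end{aligned}
$$

We apply Young's inequality to the second term, and then Lemma 3.1 to $Z/(C\lambda)$. Since $\lambda\le2$, a fixed small $c_0$ allows us to absorb the gradient terms. This choice determines $\delta$. For $\log N\le D\le\delta N$, we obtain

$$
\frac d{dt}\int\Phi^2g_N\ge-C_1D\lambda\int\Phi^2g_N-CN^Ce^{-2D}.
$$

Choose $D_0=C_0\log N$, with $C_0\geq1$ so large that the last term, integrated over $[0,N]$, is at most $e^{-D}$ for $D\ge D_0$. We may assume $D_0\le\delta N$, since otherwise (5.1) suffices. Put

$$
Y(t)=\int\Phi(t)^2\rho(t)^{\otimes N}\le1.
$$

Grönwall's lemma, (4.1) and (4.7) show that

$$
Y(s)\le Ce^{D/2}\big(Y(t)+e^{-D}\big) \tag{5.2}
$$

whenever $s\le t\le T$, $C_1\int_s^t\lambda\le1/2$ and $D_0\le D\le\delta N$.

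*Step 3: optimizing the scale.* The function $Y$ does not depend on $D$, so we can choose $D$ according to the value of $Y(t)$.

- If $Y(t)\ge e^{-D_0}$, then $Y(s)\le1\le e^{D_0/2}Y(t)^{1/2}$.
- If $e^{-\delta N}\le Y(t)<e^{-D_0}$, the choice $D=\log(1/Y(t))$ gives $Y(s)\le CY(t)^{1/2}$.
- If $Y(t)<e^{-\delta N}$, the choice $D=\delta N$ gives $Y(s)\le Ce^{-\delta N/2}$. The backward evolution contracts $L^2(dx)$, so we also have $Y(s)\le e^{C_2N}Y(t)$. A weighted geometric mean gives $Y(s)\le CY(t)^\gamma$, for a fixed $\gamma\in(0,1/2]$ such that $C_2\gamma\le\delta(1-\gamma)/2$.

In all cases, $Y(s)\le Ce^{D_0/2}Y(t)^\gamma$. Since $\int_0^N\lambda\le1+1/\sigma$, a bounded number of such intervals covers $[0,T]$. Iterating, we find $\gamma_*>0$, independent of $T$, $N$ and $\varepsilon$, such that

$$
Y(0)\le e^{CD_0}Y(T)^{\gamma_*}.
$$

Let $\mathsf T=e^{TL}$. Approximating indicators in $L^2$, we deduce that every Borel set $A\subset\mathbb T^{2N}$ satisfies

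$$
\int(\mathsf T\mathbf 1_A)^2(\rho^0)^{\otimes N}\le e^{CD_0}\left(\int_A\rho(T)^{\otimes N}\right)^{\gamma_*}. \tag{5.3}
$$

*Step 4: the entropy bound.* The density $f_N^\varepsilon(T)$ is smooth and positive. Set

$$
p=\frac4{\gamma_*},\qquad \phi=\left(\frac{f_N^\varepsilon(T)}{\rho(T)^{\otimes N}}\right)^{1/p}.
$$

The set $\{\phi>2^l\}$ has $\rho(T)^{\otimes N}$-measure at most $2^{-lp}$. Since $\phi\le1+\sum_{l\ge0}2^{l+1}\mathbf 1_{\phi>2^l}$, estimate (5.3) gives

$$
\|\mathsf T\phi\|_{L^2((\rho^0)^{\otimes N})}\le1+e^{CD_0}\sum_{l\ge0}2^{l+1}4^{-l}\le e^{C'D_0}.
$$

By Jensen's inequality and the variational formula for entropy,

$$
\begin{aligned}
\frac2pH(T)=\int f_N^0\,\mathsf T(2\log\phi)&\le\int f_N^0\log\big((\mathsf T\phi)^2\big)\\
&\le H(0)+\log\int(\mathsf T\phi)^2(\rho^0)^{\otimes N}.
\end{aligned}
$$

Thus $H(T)\le C(H(0)+D_0)$, uniformly in $\varepsilon$.

For fixed $N$ and $t$, Appendix B shows that $f_N^\varepsilon(t)\to f_N(t)$ in total variation as $\varepsilon\to0$. Lower semicontinuity of relative entropy concludes the proof. ∎

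### 5.2. Proof of Theorem 2.3

Here no two-body correction is needed. Let $P$ be the Liouville operator with kernel $K_\varepsilon$, and take

$$
\mu=\bar f,\qquad g_N=\bar f^{\otimes N},\qquad \chi=1,\qquad S=0.
$$

Step 4 in the proof of Proposition 4.2, with $\psi_\varepsilon$ in place of $\psi_a$, gives (4.8) with $R=0$ and

$$
Z(x,x')=-\big(\psi_\varepsilon(x-x')-\psi_\varepsilon\star\bar f(x)\big)\nabla^\perp\log\bar f(x).
$$

Equation (1.3) gives $|V|\le C\lambda(1+N\varepsilon)\le2C\lambda$. If $D\ge\log(1/\varepsilon)$, then $a\le\varepsilon$ and $|Z|\le C\lambda\,\omega_a(x-x')$.

All conclusions of Proposition 4.2 that were used above therefore hold. Steps 1 to 4 of Section 5.1 apply with $\bar f$ in place of $\rho$ and $D_0=C_0\log(1/\varepsilon)$. ∎

## 6. Failure of the McKean–Vlasov approximation

We prove Proposition 2.4. Subtracting the two limit equations at $t=0$ gives

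$$
\partial_t(\rho-\bar f)\big|_{t=0}=-\mathcal A\big((\rho^0)^2\big).
$$

The symbol of $\mathcal A$ has positive real part at every $\xi\ne0$. The right side is therefore nonzero unless $\rho^0$ is constant. Hence $\rho(t)\ne\bar f(t)$ for small $t>0$, and the first assertion follows from Corollary 2.2.

For the second, the kernel $J$ in (A.1) is bounded below by some $j_0>0$ depending only on $m$. Since $\int\rho=1$, the double integral term in (A.2) is at least

$$
j_0\int\rho(x')\int\big(\rho(x)-\rho(x')\big)^2dx\,dx'\ge j_0\|\rho-1\|_{L^2}^2.
$$

Poincaré's inequality and Grönwall's lemma give the stated decay. Finally, if $\bar f$ depends only on one coordinate, then $K\star\bar f$ is orthogonal to $\nabla\bar f$, and (1.3) reduces to the heat equation. ∎

## Appendix A. Well-posedness of the limit equations

**Lemma A.1.** *Equation (2.2) has a unique global smooth solution with initial datum $\rho^0$. It has mass one and satisfies*

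$$
\min\rho^0\le\rho\le\max\rho^0,\qquad \|\rho(t)-1\|_{C^l}+\|\partial_t\rho(t)\|_{C^l}\le C_le^{-\sigma t}\quad(l\ge0).
$$

*The same holds for (1.3).*

*Proof.* We treat (2.2). For (1.3), omit the terms containing $\mathcal A$.

As a distribution, $\nabla^\perp\psi=\mathrm{p.v.}\,K+b\delta_0$, and $K_0$ has zero angular average. By Calderón–Zygmund theory, convolution with $K$ is bounded on the Bessel potential spaces $H^{s,8}$. The operator $\mathcal A$ has order one. Therefore the nonlinearity

$$
\mathcal N(\rho)=\operatorname{div}(\rho\,K\star\rho)+\mathcal A(\rho^2)
$$

has mean zero and satisfies

$$
\|\mathcal N(\rho)\|_{H^{-1,8}}\le C\|\rho\|_\infty^2,\qquad \|\mathcal N(\rho)\|_{H^{s-1,8}}\le C_s\|\rho\|_{H^{s,8}}^2\quad(s\ge1/2).
$$

The second bound holds because $H^{s,8}$ is an algebra, and its bilinear version holds as well. A contraction argument in Duhamel's formula gives a unique local smooth solution.

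A linear change of variables in the integral formula for $(-\Delta)^{1/2}$ gives

$$
2\pi\mathcal Q\phi(x)=\mathrm{p.v.}\int_{\mathbb T^2}\big(\phi(x)-\phi(x')\big)J(x-x')\,dx', \tag{A.1}
$$

where $J$ is the periodization of an even function comparable to $|y|^{-3}$. While $\rho$ is positive, $\mathcal A(\rho^2)$ is thus nonnegative at its maxima and nonpositive at its minima. The maximum principle gives the pointwise bounds.

On mean-zero functions, $e^{\sigma t\Delta}$ maps $H^{s-1,8}$ to $H^{s+1/2,8}$ with norm at most $Ct^{-3/4}e^{-\sigma t}$, which is integrable on $(0,\infty)$. Starting from the $L^\infty$ bound, Duhamel's formula successively bounds $\rho$ in $H^{1/2,8},H^{1,8},\dots$, uniformly in time. Hence the solution is global and all its derivatives are bounded.

The two transport terms do not contribute to the $L^2$ balance, which reads

$$
\begin{aligned}
&\frac12\frac d{dt}\|\rho-1\|_{L^2}^2+\sigma\|\nabla\rho\|_{L^2}^2\\
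&\qquad+\frac12\iint\big(\rho(x)+\rho(x')\big)\big(\rho(x)-\rho(x')\big)^2J(x-x')\,dx\,dx'=0.
\end{aligned}\tag{A.2}
$$

Thus $\|\rho(t)-1\|_{L^2}\le Ce^{-4\pi^2\sigma t}$. Interpolation gives the decay in $C^l$, and the equation gives that of $\partial_t\rho$. ∎

## Appendix B. Well-posedness of the particle system

Fix $N$. The drift is smooth away from collisions, so (1.1) has a unique solution as long as the minimal distance stays bounded away from zero. Let $\tau_\Lambda$ be the first time at which this distance is at most $e^{-\Lambda}$. Take $\chi$ as in (4.6), where $\Lambda$ is now any large number, and let $L$ be the generator with kernel $K_\varepsilon$, $\varepsilon\le e^{-\Lambda}$.

By (4.2) and the derivative bounds for the factors of $\chi$,

$$
|L\chi|\le C_N\mathbf 1_\Omega\sum_q\mathbf 1_{r_q\le e^{-\Lambda/2}}\left[\frac1{\Lambda^2r_q^2}+\frac1{r_q}\Big(1+\sum_{q'\ne q}r_{q'}^{-2}\Big)\right].
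$$

Hence $\|L\chi\|_{L^1}\le C_N(\Lambda^{-1}+\Lambda e^{-\Lambda/2})$.

Start from Lebesgue measure. The regularized process is then stationary, and it coincides with the singular process up to $\tau_\Lambda$. Since $\chi$ vanishes at that time, Dynkin's formula gives

$$
\mathbb P(\tau_\Lambda\le T)\le\int(1-\chi)+T\|L\chi\|_{L^1}\longrightarrow0\qquad\text{as }\Lambda\to\infty.
$$

The solution is therefore almost surely global and free of collisions for Lebesgue-almost every initial configuration, and so for every initial density.

The regularized and singular processes, driven by the same noise, agree until the minimal distance reaches $\varepsilon$. Their laws on $[0,T]$ thus converge in total variation as $\varepsilon\to0$. ∎
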